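\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\setlist{nosep,topsep=1ex}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\Oh}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\Sweep}{\mathsf{Sweep}}
\newcommand{\Or}{\mathsf{Or}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Rand}{\mathsf{Random}}

\title{Truly Subquadratic Quantum Algorithms for\\ Directed Grid Connectivity and Discrete Fr\'echet Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard algorithms for comparing two length-$n$ sequences look for a best monotone path in an $n\times n$ grid and take about $n^2$ steps. No polynomial quantum speedup has been known for this dynamic program, even in its Boolean form, where the task is to decide whether a path exists. Ambainis et al.\ [MFCS 2020] proposed the Boolean problem as the first step towards a quantum algorithm for edit distance, and they left its query complexity between $n^{1.5-o(1)}$ and the trivial $\Oh(n^2)$.

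We solve it in $\Oh(n^{2-\epsilon})$ quantum time and queries, for an absolute constant $\epsilon>0$. The same bound follows for every alignment problem in which a path is scored by its worst edge. In particular, the discrete Fr\'echet distance can be computed exactly in truly subquadratic quantum time, in any metric space with an efficient distance oracle. A classical algorithm of this speed would give an exponential improvement over exhaustive search for general CNF-SAT.

The algorithm charges its queries to the parts of the grid that it rules out permanently. At each of logarithmically many scales, Grover search saves a small constant fraction of the cost, and these savings multiply. Our $\epsilon$ is very small, and the case of paths scored by sums, which includes ordinary edit distance, remains open.
\end{abstract}

\section{Introduction}

The \emph{alignment grid} has vertex set $[0\dd n]^2$ and edges from $(i,j)$ to $(i+1,j)$, $(i,j+1)$, and $(i+1,j+1)$. Many measures of similarity between sequences are values of a best path from $(0,0)$ to $(n,n)$ in this graph. Edit distance~\cite{WF74} and dynamic time warping add up the weights along the path, while the discrete Fr\'echet distance~\cite{EM94} takes their maximum. One quadratic dynamic program computes them all.

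Can a quantum computer evaluate this dynamic program in time $\Oh(n^{2-\epsilon})$? For edit distance, progress has come from relaxing the question. Quantum approximation algorithms~\cite{BEG21} were followed by classical approximation schemes~\cite{MR26}, most recently in almost-linear time~\cite{Ope26}. For strings at distance $k\ge1$, Gibney, Jin, Kociumaka, and Thankachan~\cite{GJKT24} gave an exact quantum algorithm with running time $\Ot(\sqrt{nk}+k^2)$.\footnote{We write $\Ot(\cdot)$ to suppress factors polylogarithmic in the input size.} Its first term is optimal. The second comes from a classical dynamic program, and they point out that improving it requires beating quadratic time in general. The best conditional quantum lower bound is about $n^{1.5}$~\cite{BPS21}.

Ambainis et al.~\cite{ABI20} isolated the Boolean core of the question. In \emph{directed grid connectivity}, an oracle tells us which edges of the grid are present, and we ask whether $(n,n)$ is reachable from $(0,0)$. Every black-box algorithm for shortest paths in the grid has to solve this problem. They proved that it needs $n^{1.5-o(1)}$ quantum queries, and that its undirected version needs $n^{2-o(1)}$. Their upper bound is nontrivial only when one side of the grid is sublogarithmic. Later results on quantum divide and conquer~\cite{CKK22} and on semigroup products~\cite{LS26} speed up dynamic programs with few states, but they do not reach the square grid. To our knowledge, no $o(n^2)$ bound was known, even for query complexity. Our main result is a polynomial speedup.

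\begin{theorem}[Directed grid connectivity]\label{thm:grid}
There are a constant $\epsilon>0$ and a quantum algorithm that, given oracle access to a subgraph of the alignment grid, finds a path from $(0,0)$ to $(n,n)$ or reports that there is none. Its query and time complexity are $\Oh(n^{2-\epsilon})$.
\end{theorem}

Thus connectivity in the directed grid is polynomially easier for quantum computers than connectivity in the undirected grid. A search over thresholds extends the theorem to optimization.

\begin{theorem}[Bottleneck alignment]\label{thm:bottleneck}
Suppose that the edges of the alignment grid have weights that can be evaluated and compared in $\Ot(1)$ time. For a constant $\epsilon>0$, a quantum algorithm finds a path from $(0,0)$ to $(n,n)$ that minimizes the largest weight in $\Oh(n^{2-\epsilon})$ time.
\end{theorem}

Consequently, the following problems have exact quantum algorithms with running time $\Oh(n^{2-\epsilon})$:
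\begin{itemize}
\item Computing the discrete Fr\'echet distance of two sequences of $n$ points, with an optimal coupling. Classical algorithms save only logarithmic factors~\cite{CH26}. Already for points in the plane, a polynomial saving would solve CNF-SAT on $v$ variables in time $(2-\Omega(1))^v$ times a polynomial~\cite{Bri14}.
\item Finding an alignment of two strings whose most expensive edit is as cheap as possible, under an arbitrary table of edit costs.
\item Deciding whether a string is an interleaving (a shuffle) of two given strings.
\end{itemize}

We do not obtain a subquadratic algorithm for ordinary edit distance; Section~\ref{sec:overview} identifies the step that fails for sums. Our constant $\epsilon$ is tiny, and we have not tried to optimize it.

\section{Preliminaries}\label{sec:prelim}

We write $[a\dd a']$ for an interval of integers. Vectors are compared coordinatewise, and $\wedge$ and $\vee$ denote the coordinatewise minimum and maximum. Logarithms are binary.

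\paragraph*{Quantum Algorithms}
Inputs are given by the usual XOR oracles, and algorithms err with probability at most $1/3$. Time counts queries, elementary gates, and quantum random-access operations. In this model, a classical RAM computation can be run reversibly with polylogarithmic overhead.

\paragraph*{Chains and Cells}
A \emph{lattice relation} is a set of pairs of integers that is closed under $\wedge$ and $\vee$. A \emph{chain} of length $\ell$, width $w$, and bandwidth $b$, where $b$ divides $w$, is a sequence of lattice relations $E_0,\dots,E_{\ell-1}\subseteq[1\dd w]^2$. Their pairs, called \emph{edges}, satisfy $|u-v|\le b$, and each $E_t$ contains $(w,w)$. A \emph{path} is a vector $P=(P_0,\dots,P_\ell)$ with $(P_t,P_{t+1})\in E_t$ for all $t$. We call the indices $t$ \emph{rows}, and we think of smaller positions as lying further left. Paths are closed under $\wedge$ and $\vee$.

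Partition $[1\dd w]$ into intervals of length $b$. For such an interval $I$, the \emph{cell} $(t,I)$ consists of the edges of $E_t$ that start in $I$. There are $N=\ell w/b$ cells. A path $P$ \emph{uses} the cell $(t,I)$ if $P_t\in I$.

We encode a cell in $\Ot(b)$ bits by listing the least and greatest end $v^-(u),v^+(u)$ for each start $u$, and the set of all ends that occur in the cell; this is in the spirit of~\cite{AG95}. The pair $(u,v)$ is an edge exactly if $v$ occurs and $v^-(u)\le v\le v^+(u)$. Indeed, if $(u',v)$ is an edge, then $(u,v)$ equals $(u',v)\vee(u,v^-(u))$ or $(u',v)\wedge(u,v^+(u))$. With these encodings, a set of positions can be propagated forwards or backwards through $E_t$ in $\Ot(w)$ time. A \emph{cell query} returns the encoding of one cell.

\begin{theorem}\label{thm:chain}
There are a constant $\eta>0$ and a quantum algorithm that decides whether a chain has a path other than $(w,\dots,w)$, using $\Oh(N^{1-0.9\eta}\ell^{1.7\eta})$ cell queries and $\Ot(w)\cdot N^{\Oh(1)}$ additional time.
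\end{theorem}

\paragraph*{Boxes and Lenses}
During the algorithm, each cell is \emph{unknown}, \emph{read}, or \emph{deleted}. Only unknown cells change status, and such a change \emph{settles} the cell. A \emph{window} is an interval of rows $[a\dd a']$. It has length $a'-a$, and it contains the cells $(t,I)$ with $a\le t<a'$. From now on, paths belong to some window and may not use deleted cells. A path is \emph{known} if all cells that it uses are read. Both paths and known paths are closed under $\wedge$ and $\vee$.

A \emph{box} $[\gamma,Q]$ is the set of vectors between $\gamma$ and $Q$. Its cells are the cells $(t,I)$ of the window for which $I$ meets $[\gamma_t\dd Q_t]$, and its \emph{mass} is the number of these that are unknown. A \emph{lens} is a box $[P,Q]$ whose corners are known paths. An unknown cell of a lens lies strictly between $P$ and $Q$. If a path $R$ of the window uses such a cell, then so does the path $(R\vee P)\wedge Q$ of the lens.

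A procedure is \emph{safe} if it deletes only cells that no path of its window uses. By the last observation, for cells of a lens it suffices to check the paths of the lens. A safe procedure preserves all paths of its window and of every larger window.

\paragraph*{Programs}
We describe our algorithm as a randomized classical \emph{program} with three special instructions:
\begin{itemize}
\item $\Read$ returns the encoding of a cell, at cost $1$.
\item $\Rand(p)$ returns a uniform element of $[1\dd p]$, at cost $0$.
\item $\Or(\Pi_1,\dots,\Pi_p)$ returns the disjunction of the output bits of the programs $\Pi_i$, each run on a private copy of the state. Its cost is $\sqrt p\cdot\max_i\E[\text{cost of }\Pi_i]$.
\end{itemize}
The output bit of a program must not depend on its random choices. All other computation has cost $0$. \emph{Work} is defined in the same way as cost, except that every instruction, including halting, is charged one more unit. In Section~\ref{sec:quantum}, we turn a program into a quantum algorithm and lose only one constant factor in the cost, however deeply the $\Or$ instructions are nested.

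\paragraph*{Prices and Weights}
Let $\Phi(v,\omega)=v^{1-\eta}\omega^{\eta}$. A computation, started in a given state, has \emph{price} $(v,\omega)$ if its expected cost is at most $\Phi(v,\omega)$. It has \emph{weight} $\omega$ if it has price $(\E[F],\omega)$, where $F$ is the number of cells that it settles. H\"older's inequality gives the following rule.

\begin{fact}\label{fact:add}
Suppose that a computation is an adaptively chosen sequence of pieces and that, given the past, the $i$th piece has price $(v_i,\omega_i)$. Then the computation has price $(\E\sum_iv_i,\ \E\sum_i\omega_i)$. In particular, weights add.
\end{fact}

\section{Technical Overview}\label{sec:overview}

\paragraph*{Paying per settled cell}
The main procedure finds the leftmost path of a box. It cuts the window into $K$ shorter windows, its \emph{children}, and repeatedly asks them for leftmost and rightmost paths. We implement these requests safely, so a cell settled by one request is never paid for again. Making $Y$ requests instead of one then multiplies the cost by $Y^\eta$ instead of $Y$.

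We aim for weight $\Oh(\ell^{1.7}A^{0.1})$ on a box of length $\ell$ and mass $A$. For a square grid this is $\Oh(n^{1.9})$, which is less than the number of cells, so the average cost of a cell is polynomially small. This target allows about $K^{1.7}$ requests to the children.

\paragraph*{Fine tiles}
The paths found in a child divide it into strips, which we call \emph{tiles}. Once all tiles are very small, the children can be combined at negligible cost. For this we use extremal paths as separators, as in classical divide and conquer on grids~\cite{Hir75,AALM90}, and apply Grover search~\cite{Gro96} to the resulting pieces. However, such small tiles take far more than $K^{1.7}$ requests to produce. The cells settled by these requests are overcharged by a factor $1+\Oh(\eta\log^3K)$, which we have to recover.

\paragraph*{Leaving one child coarse}
We first make moderately small tiles in all children, within the allowed number of requests. If this settles most cells, then few are left to be overcharged. Otherwise, we can leave one child as it is and refine only the others. The problem then has just three parts: that child, everything before it, and everything after it. Grover search beats exhaustive search on three parts already for a constant number of tiles. The cells that we rule out in the coarse child thus cost at most half of the usual amount.

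This recovers about a $1/K$ fraction of the cost, which is more than enough when $\eta$ is small. The attempt is wasted if the path lies very close, so we make it only with a small probability.

\paragraph*{Why sums are different}
The proof relies on the fact that a dead end is useless for all later requests. With additive weights, a region that is useless for one pair of endpoints may be essential for another pair. An expensive request then need not settle anything, and our accounting does not apply.

\section{Finding the Leftmost Path}\label{sec:sweep}

\subsection{Recursive Algorithm}

Fix a sufficiently large constant $K_0$, and then a sufficiently large power $K$ of $16$. Put
\[
\eta=K^{-4},\qquad \delta=K^{-3/2},\qquad q=K^{-11/4},\qquad K_1=2^{\log^3K}.
\]
In this section, $\Oh(\cdot)$ hides only constants that are independent of $K_0$ and $K$. Note that
\begin{equation}\label{eq:small}
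(K_1^2)^{\eta/(1-\eta)}=1+\Oh(\eta\log^3K)\le2 .
\end{equation}
For a constant $D\ge3$ chosen below, let $\sigma(1)=D$ and $\sigma(\ell)=D(K\ell)^{1.7}$ for $\ell\ge2$.

\begin{proposition}\label{prop:sweep}
Let $[\gamma,Q]$ be a box of length $\ell$ and mass $A$, where $Q\ge\gamma$ is a known path. There is a procedure $\Sweep(\gamma,Q)$ of weight $\sigma(\ell)A^{0.1}$ that returns the least path of the box and makes it known. It settles only cells of the box, and it deletes only cells that no path of the box uses.
\end{proposition}

By reflecting the positions, we get the same statement for the greatest path of a box whose lower corner is a known path. We prove both statements by induction on $\ell$. A call of mass $0$ is answered at once from the read cells.

For $\ell=1$, list the unknown cells of the box that lie to the left of the first read cell containing an edge of the box. By exponential and binary search with $\Or$, find the first listed cell that contains an edge of the box. Read it and delete the listed cells before it; if there is no such cell, delete the whole list. This settles $F$ cells at cost $\Oh(\sqrt F)$, which is at most $\Phi(F,D)$ if $D$ is large enough.

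Now let $\ell\ge2$. Choose rows $t_0<\dots<t_k$, where $k=\min(K,\ell)$, that cut the window into \emph{children} $[t_{j-1}\dd t_j]$ of length at most $\ell'=\lceil\ell/K\rceil$. Put $\sigma'=\sigma(\ell')$. Checking the cases $\ell\le K$ and $\ell>K$ separately gives
\begin{equation}\label{eq:sigma}
\sigma'\le4K^{-1.7}\sigma(\ell).
\end{equation}
We state three consequences of the induction hypothesis here and prove them in Sections~\ref{sec:probe} and~\ref{sec:solve}.

\begin{lemma}[Probing]\label{lem:probe}
Consider a lens $[P,Q]$ of length at most $\ell'$ and mass $M$, a row $t$, and a position $x\in[P_t\dd Q_t]$. A safe procedure of weight $\Oh(\sigma'M^{0.1})$ finds the least path $R$ of the lens with $R_t\ge x$ and makes it known. It settles only cells of the lens. The same holds for the greatest path with $R_t\le x$.
\end{lemma}

We maintain a lens $[P^j,Q]$ in each child $j$, where $Q$ is restricted to the child. Each of the two end rows $e$ of the child defines a \emph{fan}: the monotone map that sends $u\in[1\dd Q_e]$ to the least path $\varphi(u)$ of the lens with $\varphi(u)_e\ge u$. Thus $\varphi(1)=P^j$.

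For each fan, we store a set of \emph{breakpoints}, including $1$ and $Q_e$, at which $\varphi(u)$ is a known path. Consecutive breakpoints $u<u'$ bound a \emph{tile} $[u\dd u']$. Its cells and its mass are those of the lens $[\varphi(u),\varphi(u')]$. Different tiles of a fan have no unknown cell in common. A tile is \emph{atomic} if $u'=u+1$. On such a tile, $\varphi$ is completely known, whatever the mass.

\begin{lemma}[Splitting]\label{lem:split}
Given a non-atomic tile of mass $M\ge1$, a safe procedure of weight $\Oh(\sigma'M^{0.1})$ inserts at most two breakpoints so that each resulting non-atomic tile has mass at most $3M/4$. It settles only cells of the tile.
\end{lemma}

Let $c$ be an absolute constant valid in both lemmas, and put $\tau(s)=\Phi(s,c\sigma's^{0.1})$. A probe or split of mass at most $s$ has expected cost at most $\tau(s)$. Also, $\tau(s/r)\le r^{-0.9}\tau(s)$ for $r\ge1$.

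To \emph{refine} some tiles \emph{to $s$} means to split them repeatedly until each non-atomic one has mass at most $s$. If the non-atomic tiles have total mass at most $rs$, where $r\ge2$, this takes $\Oh(r\log r)$ splits: there are $\Oh(\log r)$ generations, with at most $r$ splits in each.

A fan is \emph{$(r,s)$-fine} on an interval if the interval is covered by consecutive tiles such that each non-atomic one has mass at most $s$, and all but the last have total mass at most $rs$.

Given \emph{caps} $h_0,\dots,h_k\in\{1,2,\dots\}\cup\{\infty\}$, define the lattice relations
\[
\mathcal R_j=\bigl\{\bigl(\min(R_{t_{j-1}},h_{j-1}),\ \min(R_{t_j},h_j)\bigr): R\text{ is a path of the lens }[P^j,Q]\bigr\}.
\]
A \emph{solution} of this \emph{capped chain} is a vector $(z_0,\dots,z_k)$ with $(z_{j-1},z_j)\in\mathcal R_j$ for all $j$. The variable $z_i$ ranges over $[1\dd\min(h_i,Q_{t_i})]$, and we call it the variable of the fans with end row $t_i$. Solutions of a \emph{subchain}, formed by consecutive relations, are defined in the same way.

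\begin{lemma}[Solving]\label{lem:solve}
Consider a subchain and a box for its variables. Suppose that each of its fans is $(r,s)$-fine on the interval allowed for its variable, where $r\ge1$. Then the least or greatest solution in the box can be found, or shown not to exist, at expected cost $K^{\Oh(\log K)}r^{2/3}\tau(s)$. The procedure reads only unknown cells of the non-atomic tiles involved, and it restores the state when it returns.
\end{lemma}

\paragraph*{The algorithm}
First, call $\Sweep$ on the restriction of $[\gamma,Q]$ to each child $j$, and let $P^j$ be the result. For each of the $2k$ fans, compute $\varphi(Q_e)$ by a probe.

At any time, let $Z$ be one plus the number of cells settled so far in the present call. For a breakpoint $u$ of a fan in child $j$, let $\mu(u)$ be the mass of $[P^j,\varphi(u)]$. Repeat the following \emph{round}.

\begin{enumerate}
\item\label{step:prep} \emph{Preparation.} While some fan has a non-atomic tile $[u\dd u']$ with $\mu(u)<Z$ and mass greater than $(\mu(u)+\delta Z)/K_0$, split that tile.

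For the rest of the round, freeze $Z$ and $\mu$, and call the current breakpoints \emph{prepared}. For a fan and $d\in[\delta Z,Z]$, let $\beta(d)$ be its first prepared breakpoint with $\mu\ge d$, or $\infty$ if there is none. The tiles within $[1\dd\beta(d)]$ form the \emph{$d$-zone} of the fan.

\item \emph{Choice of mode.} With probability $1-q$, the round is \emph{plain}, and we set $d_j=\delta Z$ for every child $j$. Otherwise, we choose a \emph{special} child uniformly at random. We set $d_j=\delta Z$ for that child and $d_j=Z$ for all others.

\item\label{step:search} \emph{Search.} In each non-special child $j$, refine the $d_j$-zones of both fans to $s_1:=Z/K_1$. Let $h_i$ be the minimum of $\beta(d_j)$ over the fans with variable $z_i$, where $j$ is the child of the fan. Compute the least solution $z$ of the capped chain, as explained below. Double $d_j$ for every child $j$ that has $d_j<Z$ and a fan whose variable equals $\beta(d_j)$. Repeat this step until nothing is doubled.

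\item\label{step:advance} \emph{Advance.} In each child $j$, take for each fan the last prepared breakpoint $u$ that does not exceed its variable. Replace $P^j$ by the maximum of the two paths $\varphi(u)$. Delete the unknown cells between the old and the new $P^j$, and replace each stored $\varphi(u)$ by $\varphi(u)\vee P^j$.

\item\label{step:finish} \emph{Termination.} If $z_i<h_i$ for all $i$, evaluate each fan at its variable by a probe. In each child, take the maximum of the two results, and return the concatenation of these paths.
\end{enumerate}

After preparation, each non-atomic tile of a $d$-zone has mass at most $2d/K_0$, and all its tiles but the last have total mass below $d$. Hence its non-atomic tiles have total mass at most $2d$. The fan is $(K_0/2,2d/K_0)$-fine on the zone, and it becomes $(K_1,s_1)$-fine after refinement. In a plain round, we can therefore compute $z$ by Lemma~\ref{lem:solve}, at expected cost at most
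\begin{equation}\label{eq:fine}
K^{\Oh(\log K)}K_1^{2/3}\tau(s_1)\le K_1^{3/4}\tau(s_1).
\end{equation}
In the other mode, we use the following lemma, also proved in Section~\ref{sec:solve}. The constant in its bound does not depend on $K$.

\begin{lemma}[One coarse child]\label{lem:special}
If $j$ is the special child, then $z$ can be computed at expected cost $\Oh(K_0^{2/3})\,\tau(2d_j/K_0)$. The procedure reads only unknown cells of non-atomic tiles in the zones, and it restores the state when it returns.
\end{lemma}

\paragraph*{Correctness and progress}
Let $\Lambda$ be the least path of $[\gamma,Q]$. We maintain the invariant $\gamma\le P^j\le\Lambda$ on every child $j$. It holds after the initial calls. These calls delete no cell used by a path of $[\gamma,Q]$, and neither do probes or splits.

Fix the state after a preparation. Let $h^*$ be the caps obtained when all $d_j$ equal $Z$. The vector $(\Lambda_{t_i})_i\wedge h^*$ is a solution for these caps, so their least solution $z^*$ exists and satisfies $z^*_i\le\Lambda_{t_i}$.

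In each iteration of Step~\ref{step:search}, we have $h\le h^*$ and $z^*\wedge h$ is a solution, so $z\le z^*$. In the last iteration, a fan whose variable equals $\beta(d_j)$ has $d_j=Z$. Thus each $i$ satisfies $z_i<h_i$ or $h_i=h_i^*$. It follows that $z$ is also a solution for $h^*$. Hence the final $z$ equals $z^*$, \emph{regardless of the mode}.

Since $z_i\le\Lambda_{t_i}$, the paths $\varphi(u)$ used in Step~\ref{step:advance} are at most $\Lambda$. So this step preserves the invariant and deletes only cells to the left of $\Lambda$. It also updates the fans correctly.

If $z_i<h_i$ for all $i$, then each $(z_{j-1},z_j)$ is the pair of endpoints of a path of child $j$. The path built for that child in Step~\ref{step:finish} lies below this path and has endpoints at least $(z_{j-1},z_j)$, so it has exactly these endpoints. It also lies below $\Lambda$. The concatenation is thus a known path of the box that is at most $\Lambda$, and so it equals $\Lambda$.

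Let $W_j$ be the number of cells that are unknown after preparation and lie between the old and the new $P^j$, and let $W=\sum_jW_j$. These numbers do not depend on the mode. We double $d_j$ only if $z^*$ reaches $\beta(d_j)$, in which case $W_j\ge d_j$. If $d_j$ starts at $\delta Z$, its final value therefore satisfies
\begin{equation}\label{eq:level}
d_j\le2W_j+\delta Z .
\end{equation}
If the round does not return, some variable equals $\beta(Z)$, so $W\ge Z$. All these $W$ cells are settled by the end of the round. Hence $Z$ at least doubles between rounds, and the procedure terminates.

\paragraph*{Cost of preparation}
Fix a power of two $M$, and consider the splits in Step~\ref{step:prep}, over all rounds, whose tile has mass in $[M,2M)$. We claim that there are $\Oh(K_0K^{3/2})$ of them.

For each such split, record the set of unknown cells of its tile $[u\dd u']$. At that time,
\begin{equation}\label{eq:rule}
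\mu(u)+\delta Z<2K_0M .
\end{equation}
The recorded tiles of one fan that contain a given cell are nested, and $2\cdot(3/4)^3<1$. So each cell is recorded at most three times per fan, and at most six times in total.

Look at the moment of the last of these splits. By~\eqref{eq:rule}, fewer than $2K_0M/\delta$ cells have been settled. For a given fan, let $u'$ be the largest right end of a recorded tile. Its recorded cells that are still unknown are counted by $\mu(u')$. This value was at most $(2K_0+2)M$ when that tile was split, and it never increases. Therefore, at most $2K_0M/\delta+2K(2K_0+2)M$ distinct cells are recorded. Each split records at least $M$ cells, which proves the claim.

Summing over $M\le A$, the preparations have total weight $\Oh(K_0K^{3/2})\sigma'A^{0.1}$. The $\Oh(K)$ calls and probes made before the first round and in Step~\ref{step:finish} fit within the same bound.

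\paragraph*{Cost of a round}
It remains to account for Steps~\ref{step:search} and~\ref{step:advance}. If $Z=1$, all non-atomic tiles in the zones have mass $0$, so these steps cost nothing. Assume that $Z\ge2$, put $\omega_Z=c\sigma'Z^{0.1}$, and condition on the state after preparation.

We assign a price $(v,\omega)$ to each piece of the computation. Its \emph{excess} is $v$ minus the expected number of cells that it settles. There are four kinds of pieces.
\begin{itemize}
\item \emph{Refinement.} There are at most $K_1^2$ splits, each of weight $\omega_Z$. By~\eqref{eq:small},
\[
\Phi(v,\omega_Z)\le\Phi\bigl((1+\Oh(\eta\log^3K))v,\ \omega_Z/K_1^2\bigr),
\]
and we use the price on the right. The second components sum to at most $\omega_Z$. The expected excess is $\Oh(\eta\log^3K)$ times the expected number of cells settled by refinement. This number is at most $\sum_j4d_j\le4KZ$. In a plain round, it is at most $8W+4K^{-1/2}Z$ by~\eqref{eq:level}.

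\item \emph{Solving in a plain round.} Step~\ref{step:search} has at most $K^2$ iterations. By~\eqref{eq:fine}, their solves cost at most $K^2K_1^{3/4}\Phi(Z/K_1,\omega_Z)\le\Phi(\eta Z,\omega_Z)$ in expectation. The excess is $\eta Z$.

\item \emph{Solving with special child $j$.} The bounds of Lemma~\ref{lem:special} form a geometric series. In terms of the final $d_j$, their sum is at most
\[
\Oh(K_0^{2/3})\,\Phi(2d_j/K_0,\omega_Z)\le\Phi(d_j/4,\omega_Z).
\]
Here we choose $K_0$ so that the factor $\Oh(K_0^{2/3})$ is at most $(K_0/8)^{0.9}$. By~\eqref{eq:level}, the excess is at most $W_j/2+\delta Z$.

\item \emph{Advancing.} This has price $(0,0)$, so its excess is never positive. The state of a special child $j$ has not changed since preparation. All of its $W_j$ cells are deleted here, so in that mode the excess is at most $-W_j$.
\end{itemize}
A uniformly random child has $\E[W_j]\ge W/K$. The expected excess of the round is thus at most
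\[
\Oh(\eta\log^3K)\bigl(W+K^{-1/2}Z+qKZ\bigr)+\eta Z+q\delta Z-\frac{q}{2K}W .
\]
Since $q/K=\eta K^{1/4}$, the coefficient of $W$ is negative for large $K$. Since $q\delta=\eta K^{-1/4}$ and $qK=K^{-7/4}$, the other terms sum to at most $2\eta Z$. In either mode, the second components of the prices sum to at most $2\omega_Z$.

\paragraph*{Total cost}
Let $F\le A$ be the number of cells settled by the whole call. Because $Z$ at least doubles and never exceeds $F+1$, the rounds with $Z\ge2$ satisfy $\sum Z\le4F$ and $\sum\omega_Z=\Oh(\sigma'A^{0.1})$. By Fact~\ref{fact:add}, the call has price
\[
\bigl((1+8\eta)\E[F],\ \Oh(K_0K^{3/2})\,\sigma'A^{0.1}\bigr).
\]
As $(1+8\eta)^{1-\eta}\le(e^8)^\eta$, we may drop the factor $1+8\eta$ if we multiply the second component by $e^8$. By~\eqref{eq:sigma}, the call has weight
\[
\Oh(K_0K^{-0.2})\,\sigma(\ell)A^{0.1}\le\sigma(\ell)A^{0.1}
\]
for large $K$. This proves Proposition~\ref{prop:sweep}, given the four lemmas.

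\subsection{Probing and Splitting}\label{sec:probe}

$\Sweep$ is not safe in general, because a path that leaves the box may use a cell that it deletes. A probe avoids this by first constructing a suitable lower corner.

\begin{proof}[Proof of Lemma~\ref{lem:probe}]
By symmetry, we only describe how to find the least path. We may assume that $x>P_t$ and $M\ge1$.

\emph{Length one.} Let the window be $[a\dd a+1]$. Read the unknown cells of the lens whose intervals meet $[x-b\dd x+b]$. There are at most three, so this has weight $3$. Then call $\Sweep(\gamma,Q)$, with $\gamma=(x,P_{a+1})$ if $t=a$ and $\gamma=(\max(P_a,x-b),x)$ otherwise. By the bandwidth bound, the paths of this box are exactly the paths $R$ of the lens with $R_t\ge x$. Each unknown cell of the box lies to the right of $x+b$, so every path of the lens that uses it lies in the box. Hence the call is safe.

\emph{A safe call for longer windows.} Let an interior row $m$ cut the window into two parts, and let $P_m<x'\le Q_m$. Suppose that in each part we have a known path $G$ of the lens with $G_m\le x'$ and the following property:
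\begin{itemize}
\item[$(*)$] if a path $R$ of the whole lens has $R_s>G_s$ in some row $s$ of that part, then $R_m\ge x'$.
\end{itemize}
Let $\gamma$ agree with the two paths $G$, except that $\gamma_m=x'$. If $R$ is a path of the lens with $R_m\ge x'$, then $R\vee\gamma$ equals $R\vee G$ on each part, so it is a path of $[\gamma,Q]$.

We claim that $\Sweep(\gamma,Q)$ is safe. Suppose that a path $R$ of the lens uses an unknown cell $(s,I)$ of $[\gamma,Q]$. Since $G$ is known, $I$ lies to the right of $G_s$. By $(*)$, we have $R_m\ge x'$. The path $R\vee\gamma$ of the box then uses the same cell, so the cell is not deleted.

Let $\Lambda$ be the result of this call. Then $\Lambda\le R\vee\gamma$ for every path $R$ of the lens with $R_m\ge x'$. In particular, $\Lambda_m$ is the least value of $R_m$ among these paths.

\emph{Interior row $t$.} Take $m=t$ and $x'=x$. In each part, let $G$ be the greatest path with $G_m\le x-1$. Property $(*)$ holds by maximality. After computing $\Lambda$, find in each part the least path whose position in row $m$ is at least $\Lambda_m$. Both pass through $\Lambda_m$, and their concatenation is the answer. This uses one call of $\Sweep$ and four probes at end rows.

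\emph{End row $t$.} Let $m$ be a middle row. In the part containing $t$, recursively find the least path $U$ with $U_t\ge x$, and put $x'=U_m$. If $x'=P_m$, return $U$ extended by $P$. Otherwise, take $G=U$ in this part. In the other part, recursively find the greatest path $G$ with $G_m\le x'-1$.

To check $(*)$ for $U$, suppose that $R_s>U_s$ and $R_m<U_m$. Following $U$ from row $t$ to row $s$, and $R\wedge U$ from row $s$ to row $m$, gives a path that contradicts the minimality of $U$.

The desired path $R$ is at least $U$ on the part containing $t$. There we have $\Lambda\le R\vee\gamma=R$. Also $R\le\Lambda$, because $\Lambda_t\ge x$. So $R$ equals $\Lambda$ on that part. On the other part, $R$ is the least path whose position in row $m$ is at least $\Lambda_m$, and a third recursive probe finds it.

\emph{Weight.} All calls have mass at most $M$. A probe at an end row of a window of length at most $\lambda$ thus has weight $f(\lambda)M^{0.1}$, where $f(1)=\sigma(1)+3$ and $f(\lambda)=3f(\lceil\lambda/2\rceil)+\sigma(\lambda)$. Since $3<2^{1.7}$, we get $f(\lambda)=\Oh(\sigma(\lambda))$. The bound for interior rows follows.
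\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $[u\dd u']$ be a tile of the fan with end row $e$. For a row $s$ and a position $y$ with $\varphi(u)_s\le y<\varphi(u')_s$, define the \emph{key} of $(s,y)$ as $\max\{x:\varphi(x)_s\le y\}$. It lies in $[u\dd u'-1]$.

One probe computes the key. Let $R$ be the greatest path of $[\varphi(u),\varphi(u')]$ with $R_s\le y$. For $x\in[u\dd u']$, the conditions $\varphi(x)_s\le y$, $\varphi(x)\le R$, and $x\le R_e$ are equivalent. So the key is $R_e$.

List the $M$ unknown cells of the tile, and give the cell $(s,I)$ the key of $(s,\min I)$. Pick a listed cell uniformly at random, compute its key $x$, and compute $\varphi(x)$ and $\varphi(x+1)$ by two more probes. An unknown cell between $\varphi(u)$ and $\varphi(x)$ has key less than $x$. One between $\varphi(x+1)$ and $\varphi(u')$ has key greater than $x$. With probability at least $1/2$, both numbers of cells are at most $3M/4$.

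Repeat with the same list until this happens. The keys do not change, because probes are safe. Then insert the breakpoints $x$ and $x+1$; the tile between them is atomic. The expected number of probes is at most six.
\end{proof}

\subsection{Solving Capped Chains}\label{sec:solve}

We start with a divide-and-conquer lemma for any sequence of $k$ lattice relations on variables $z_0,\dots,z_k$. To \emph{solve} a subchain in a box means to find its least or its greatest solution there, as requested, or to report that there is none. A \emph{mark} is a pair $(i,x)$. It is \emph{active} in a box $[a,a']$ if $a_i\le x<a'_i$.

\begin{lemma}\label{lem:marks}
Fix a box and a set of at most $\nu$ marks, where $\nu\ge1$. Suppose that, at expected cost $B$ and without changing the state, we can solve
\begin{enumerate}[label=(\roman*)]
\item any single relation in any sub-box, and
\item any subchain in any sub-box in which its variables have no active mark.
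\end{enumerate}
Then we can solve the whole chain at expected cost $C_k\nu^{2/3}B$, where $C_k=k^{\Oh(\log k)}$.
\end{lemma}

\begin{proof}
By symmetry, we look for the least solution $z$. Let $k\ge2$. The variable with index $m=\lfloor k/2\rfloor$ cuts the chain into two halves, each with at most $\lceil k/2\rceil$ relations.

We first show how to \emph{cut} a box $[a,a']$ at an active mark $(i,x)$, using three solves of halves. Assume that $i\le m$; otherwise, exchange the halves. Find the greatest solution of the first half whose $i$th coordinate is at most $x$. If there is none, just raise $a_i$ to $x+1$. Otherwise, let $y$ be its $m$th coordinate.

In each half, find the least solution whose $m$th coordinate is at least $y$. In the first half, it has $m$th coordinate $y$ and $i$th coordinate at most $x$. In the second half, use the restriction of $a'$ if there is no such solution. Let $g$ be the concatenation of the two vectors, with $g_m=y$.

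If $z_m\le y$, then $z\wedge g$ is a solution, so $z\le g$. If $z_m>y$, then $z\ge g$ and $z_i>x$. Thus $z$ lies in $[a,g]$ or in $[g',a']$, where $g'$ is $g$ with its $i$th coordinate raised to $x+1$. No mark is active in both boxes.

Always cut at the median active mark of the variable with the most active marks. Each new box then keeps at most a $1-1/(2k+2)$ fraction of the active marks. For a parameter $r\ge2$, cut until every box has at most $\nu/r$ active marks. There are $\Oh(k\log r)$ generations with at most $r$ cuts each, so we make $p=\Oh(kr\log r)$ cuts.

The resulting boxes are ordered: every vector of a box is at most every vector of a later box. One of them contains $z$, if $z$ exists. Therefore, $z$ is the least solution of the first box that has any solution. Find this box by binary search with $\Or$, and solve it.

Let $T_k(\nu)$ bound the expected cost for at most $k$ relations and $\nu$ active marks. Then $T_1(\nu)\le B$, and $T_k(\nu)\le B$ for $\nu<1$. In the remaining cases,
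\[
T_k(\nu)\le3p\,T_{\lceil k/2\rceil}(\nu)+\Oh(\sqrt p)\,T_k(\nu/r).
\]
Choose $r=k^{\Oh(1)}$ so that the factor $\Oh(\sqrt p)$ is at most $r^{2/3}/2$. Induction gives $T_k(\nu)\le C_k\nu^{2/3}B$ for $\nu\ge1$, where $C_1=1$ and $C_k=k^{\Oh(1)}C_{\lceil k/2\rceil}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
Every solve below restores the state before it returns.

\emph{Few breakpoints suffice.} Take the tiles that witness that a fan is $(r,s)$-fine, and add up their masses from left to right. Keep the first and last breakpoints, and both ends of each tile at which the running total reaches a new multiple of $s$. Ignore the other breakpoints. There are at most $r+1$ such tiles, and each merged tile has mass below $s$. So $\Oh(r)$ breakpoints remain, and each non-atomic tile still has mass at most $s$.

We use the remaining breakpoints as marks for the variable of the fan. In a box without active marks, the interval of each variable lies within a single tile of each of its fans.

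\emph{A single relation.} The least pair of $\mathcal R_j$ above $(x,y)$ is obtained by evaluating the two fans at $x$ and $y$, taking the maximum of the two paths, and capping its endpoints. Each evaluation is either stored or takes one probe in a non-atomic tile.

For the greatest pair below $(x,y)$, let $\bar x=\infty$ if $x=h_{j-1}$ and $\bar x=x$ otherwise, and define $\bar y$ likewise. The pair consists of the capped endpoints of the greatest path of the lens with endpoints at most $(\bar x,\bar y)$. So its first coordinate is the largest $u\le x$ for which the path $\varphi(u)$ of the first fan has endpoints at most $(\bar x,\bar y)$.

This $u$ is determined by two keys, as in the proof of Lemma~\ref{lem:split}. The stored paths tell us the tile of each key. A probe is needed only if that tile is non-atomic and is among those covering the allowed interval. The second coordinate is found in the same way from the other fan. Hence a single relation is solved at expected cost $\Oh(\tau(s))$.

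\emph{Single tiles.} Let $T(s)$ bound the expected cost of solving a subchain when each fan is confined to one tile that is atomic or has mass at most $s$.

Suppose that $s<1$. Then all relevant values of the fans are known paths. Every pair of $\mathcal R_j$ in the box is witnessed by the maximum of two such paths. So the read cells determine the answer, and $T(s)=0$.

Otherwise, refine each of these tiles to $s/r'$, for a parameter $r'\ge2$. Each fan becomes $(r',s/r')$-fine, and Lemma~\ref{lem:marks} gives
\[
T(s)\le\Oh(Kr'\log r')\,\tau(s)+C_K\cdot\Oh(Kr')^{2/3}\bigl(T(s/r')+\Oh(\tau(s/r'))\bigr).
\]
Choose $r'=K^{\Oh(\log K)}$ so that the coefficient of $T(s/r')$ is at most $(r')^{0.9}/2$. Since $\tau(s/r')\le(r')^{-0.9}\tau(s)$, we obtain $T(s)\le K^{\Oh(\log K)}\tau(s)$.

The lemma now follows from Lemma~\ref{lem:marks}, with $\Oh(Kr)$ marks and $B=T(s)+\Oh(\tau(s))$.
\end{proof}

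\begin{proof}[Proof of Lemma~\ref{lem:special}]
Put $s_0=2d_j/K_0$. Since $s_0/s_1\ge2\delta K_1/K_0\ge K_1^{5/6}$, the bound~\eqref{eq:fine} is at most $\tau(s_0)$.

Compose $\mathcal R_1,\dots,\mathcal R_{j-1}$ into one lattice relation, and do the same with $\mathcal R_{j+1},\dots,\mathcal R_k$. Together with $\mathcal R_j$, this gives a chain of at most three relations. The two fans of child $j$ are $(K_0/2,s_0)$-fine. We select $\Oh(K_0)$ marks from their breakpoints, as in the previous proof, and use no other marks.

We check the hypotheses of Lemma~\ref{lem:marks} with $B=\Oh(\tau(s_0))$. For~(i), the relation $\mathcal R_j$ is solved as in the previous proof. The two composed relations are solved by Lemma~\ref{lem:solve}, within the bound~\eqref{eq:fine}.

For~(ii), we may assume that the subchain contains $\mathcal R_j$. Each fan of child $j$ is confined to one tile that is atomic or has mass at most $s_0$. Refine these two tiles to $s_1$. This takes at most $K_1^2$ splits, which together settle at most $2s_0$ cells. By Fact~\ref{fact:add} and~\eqref{eq:small}, its expected cost is at most
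\[
\Phi\bigl(2s_0,\ K_1^2c\sigma's_0^{0.1}\bigr)\le4\tau(s_0).
\]
Now all fans are $(K_1,s_1)$-fine, so Lemma~\ref{lem:solve} finishes the solve within the bound~\eqref{eq:fine}. We then restore the state.

Lemma~\ref{lem:marks}, with at most three relations, gives $z_0,z_{j-1},z_j,z_k$ at expected cost $\Oh(K_0^{2/3})\tau(s_0)$. Two more applications of Lemma~\ref{lem:solve} recover the other variables.
\end{proof}

\subsection{Work and Classical Time}\label{sec:work}

Here we only need polynomial bounds, and $\Oh_K(\cdot)$ hides constants that depend on $K$. Let each procedure call issue a dummy instruction $\Rand(1)$, so that work also counts calls.

Suppose that $\Sweep$ and probes of length at most $K^{i-1}$ and mass $M$ have expected work at most $\rho(M+1)$. For length one, this holds with $\rho=\Oh(1)$. A split then has expected work $\Oh(\rho M)$. The recurrences of Section~\ref{sec:solve} hold for work if we replace $\tau(s)$ by $\rho(s+1)$ and add $\Oh_K(1)$. So the searches of a round have expected work $\Oh_K(\rho Z)$. Preparation makes $\Oh_K(1)$ splits for each dyadic range of masses.

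Hence a $\Sweep$ of length at most $K^i$ and mass $A$ has expected work $\Oh_K(\rho(A+1))$. A probe of that length makes $\Oh_K(1)$ such calls and $\Oh_K(1)$ probes of length at most $K^{i-1}$, so it obeys the same bound. By induction, the whole program has expected work $N\ell^{\Oh_K(1)}$.

Each of the $\Oh(\log\ell)$ levels nests $\Or$ instructions to depth $\Oh_K(\log N)$. Every $\Or$ or $\Rand$ instruction has $\Oh_K(N)$ branches.

Apart from bookkeeping with cells and stored paths, the only classical task is to find extremal paths or capped solutions among read cells. This takes $\Ot(w\ell)$ time, by propagating sets of positions forwards and backwards and identifying the positions at or above each cap. Given all cells, the same method computes the output of any subprogram passed to $\Or$, since that output says whether a box contains an edge or a solution.

\section{From Programs to Quantum Algorithms}\label{sec:quantum}

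Running bounded-error Grover search for every $\Or$ would require error reduction, whose logarithmic overhead would erase our savings. Instead, we evaluate the whole program with one quantum walk. The tools are known. They come from formula evaluation~\cite{ACR10}, from the treatment of decision trees in graph composition~\cite{Cor25}, and above all from the transducers of Belovs, Jeffery, and Yolcu~\cite{BJY24}. We include a proof of the form that we need.

\begin{lemma}\label{lem:quantum}
Consider a program with a Boolean output whose input consists of $N$ cells of at most $L$ bits each. Suppose that its expected cost is at most $C$ on every input. Suppose also that $U\ge\max(N,C)$ bounds its expected work, its nesting depth, and the number of branches of each instruction. Assume that the next instruction can be computed from $i$ preceding answers in time $L(iU)^{\Oh(1)}$, and that the output of each subprogram can be computed within this time if all cells are given.

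Then a quantum algorithm computes the output with $\Oh(C+1)$ cell queries and $\Ot(L)\cdot U^{\Oh(1)}$ additional time.
\end{lemma}

\begin{proof}
Whenever a program or subprogram has issued $U^2$ instructions, let it read all cells and compute its output directly. By Markov's inequality and induction on the nesting, this adds at most $N/U^2$ times the expected work to both the expected cost and the expected work. So both increase by at most $1$. On sequences of answers that cannot occur, we stop with output $0$ when a bound on time, depth, or branching is exceeded.

\emph{A tree.} We unfold the program into a finite tree. It has constant leaves, NOT nodes, OR nodes with positive child weights $\alpha_i$, and read nodes. A read node has one child for each $L$-bit string, and its value is that of the child indexed by the true encoding of its cell.

An instruction $\Rand(p)$ becomes an OR of its continuations, with weights $p^{-1/2}$. For an instruction $\Or(\Pi_1,\dots,\Pi_p)$, let $G$ be the OR of the trees of the $\Pi_i$, with weights $p^{-1/4}$, and let $T_0,T_1$ be the trees of the two continuations. The instruction becomes
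\[
(G\text{ AND }T_1)\text{ OR }((\text{NOT }G)\text{ AND }T_0),
\]
with two copies of $G$, unit weights, and AND expressed by De Morgan's law. The root evaluates to the output of the program.

Assign a real amplitude $a$ to each node, starting with $a=1$ at the root. A NOT node passes $a$ to its child, and a read node passes $a$ to the child indexed by the true encoding. A false OR gives $a_i=\alpha_ia$ to each child. A true OR gives amplitudes $a_i$ with $\sum_i\alpha_ia_i=a$ to true children only. All other nodes get $0$.

For $\Rand(p)$, all children have the same value, and we always use $a_i=ap^{-1/2}$. At any other true OR, we select one true child. In the displayed formula, these choices can be made so that exactly one copy of $G$ and the correct continuation receive $a$. Within $G$, we have $\sum_ia_i^2=\sqrt p\,a^2$, whatever its value.

Comparing with the definitions of cost and work, we see that the sum of $a^2$ is at most $C+1$ over the read nodes and $\Oh(U)$ over all nodes.

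\emph{A walk.} Each node has one basis state, called a port, for its parent and one for each child. Let $\xi$ be the parent port of the root. The \emph{shift} fixes $\xi$ and exchanges the two ports at the ends of each edge. At a read node whose cell has encoding $x$, we join port $y$ to child $y\oplus x$. On these edges, the shift is one cell query followed by a change of side.

The \emph{coin} acts on the ports of each node separately:
\begin{itemize}
\item at a leaf, it multiplies by $(-1)^{\text{value}}$;
\item at a NOT node, it sends the parent port to the child port, and the child port to minus the parent port;
\item at a read node, it exchanges the parent port and port $0$;
\item at an OR node, it fixes the vector $(1,\alpha_1,\alpha_2,\dots)$ and negates its orthogonal complement.
\end{itemize}
Let $S$ be the shift followed by the coin. For each non-root node with amplitude $a$, put $a$ on the port joined to its parent port, and $(-1)^{\text{value}}a$ on the parent port itself. Call the resulting vector $v$. Then
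\begin{equation}\label{eq:transduce}
S(\xi+v)=(-1)^{\text{output}}\xi+v .
\end{equation}
Indeed, after the shift, a false OR holds $a(1,\alpha_1,\dots)$, which the coin fixes. A true OR holds $(a,-a_1,-a_2,\dots)$, which the coin negates. The other node types are immediate.

Write $v=v^\circ+v^\bullet$, where $v^\bullet$ is supported on the edges below read nodes. Then $\|v^\circ\|^2=\Oh(U)$ and $\|v^\bullet\|^2=\Oh(C+1)$. Moreover, $S=S^\circ O$, where $O$ is a query that acts only on those edges and $S^\circ$ does not depend on the input. We address a node by its path from the root and find its type by replaying the program. So $S^\circ$ takes time $\Ot(L)U^{\Oh(1)}$, to any inverse-polynomial precision.

\emph{Extracting the sign.} This step follows~\cite{BJY24}. Take integers $R=\Theta(C+1)$ and $H=\Theta(U)$ with large constants. Use $RH$ copies of the line spanned by $\xi$, $H$ copies of the space on which $O$ acts, and one copy of the remaining space. Consider the vector
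\[
\frac1{\sqrt{RH}}\Bigl(\sum_{i=1}^{RH}|i\rangle\xi\ +\ v^\circ\ +\ \sum_{h=1}^{H}|h\rangle v^\bullet\Bigr).
\]
Repeat the following $R$ times. Apply $O$ to all $H$ copies with one query. Then, for $h=1,\dots,H$, apply $S^\circ$ to the next unused copy of $\xi$, the common space, and the $h$th query space.

By~\eqref{eq:transduce}, this multiplies the first sum by $(-1)^{\text{output}}$ and preserves the other two terms. Their squared norm is $\|v^\circ\|^2/(RH)+\|v^\bullet\|^2/R\le10^{-4}$. We start from the first sum alone, which we can prepare. The final state is then within distance $0.02$ of $(-1)^{\text{output}}$ times the initial state, and a Hadamard test determines the sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Read the $\ell$ cells used by $Q=(w,\dots,w)$, call $\Sweep((1,\dots,1),Q)$, and report whether the result differs from $Q$. By Proposition~\ref{prop:sweep}, the expected cost is at most
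\[
\ell+\Phi\bigl(N,\sigma(\ell)N^{0.1}\bigr)=\Oh\bigl(N^{1-0.9\eta}\ell^{1.7\eta}\bigr).
\]
By Section~\ref{sec:work}, Lemma~\ref{lem:quantum} applies with $U=N^{\Oh(1)}$ and $L=\Ot(w)$.
\end{proof}

\section{Grid Connectivity and Applications}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Place the vertex $(i,j)$ in layer $i+j$ at position $j-i+n+1$, and subdivide each diagonal edge at its midpoint. Every edge now joins consecutive layers and changes the position by at most one. This drawing has no crossings, so any two edges between the same layers are comparable as pairs. They thus form a lattice relation. Compositions of lattice relations are again lattice relations.

Fix $b\le n$ and put $m=\lceil n/b\rceil$. Group the layers into blocks of $b$, the last one possibly shorter, and let $E_t$ be the reachability relation across the $t$th block. Let $w$ be the least multiple of $b$ above $2n+1$, and add the isolated edge $(w,w)$ to each $E_t$. We obtain a chain with $\ell=\Oh(m)$ and $N=\Oh(m^2)$. It has a path other than $(w,\dots,w)$ exactly if $(n,n)$ is reachable from $(0,0)$.

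A cell depends on $\Oh(b^2)$ edges of the grid. A backward pass over them computes the least and greatest end for each start, and a forward pass computes the ends that occur. So a cell query takes $\Ot(b^2)$ time. By Theorem~\ref{thm:chain}, we decide reachability in time
\[
\Ot\bigl(m^{2-\eta/10}\,b^2+n\,m^{\Oh(1)}\bigr)=\Ot\bigl(n^2m^{-\eta/10}+n\,m^{\Oh(1)}\bigr).
\]
If $m$ is a sufficiently small constant power of $n$, this is $\Oh(n^{2-2\epsilon})$ for a constant $\epsilon\in(0,1/4)$.

To recover a path, we use Hirschberg's recursion~\cite{Hir75}. Binary search, in which we remove vertices of the middle layer, finds a middle vertex of some path with $\Oh(\log n)$ reachability tests. We then recurse on both halves. An instance that spans $\lambda$ layers involves only $\Oh(\lambda)$ positions, so the construction above handles it in time $\Oh(\lambda^{2-2\epsilon})$. With $\Oh(\log n)$ repetitions of each test, the total time is $\Ot(n^{2-2\epsilon})=\Oh(n^{2-\epsilon})$.
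\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bottleneck}]
Call a threshold \emph{feasible} if the edges of at most that weight contain a path from $(0,0)$ to $(n,n)$. Maintain an infeasible lower threshold and a feasible upper threshold, initially $-\infty$ and $\infty$.

Quantum search~\cite{BBHT98} finds, in $\Ot(n)$ time and with high probability, a uniformly random edge whose weight lies strictly between the two thresholds, or reports that there is none. Test this weight by Theorem~\ref{thm:grid}, with the error reduced by repetition, and update one threshold. Each test removes a constant fraction of the remaining edges with constant probability. After $\Oh(\log n)$ tests, with high probability none remains, and the upper threshold is optimal. Theorem~\ref{thm:grid} also supplies the path. A slightly smaller $\epsilon$ absorbs the logarithmic factors.
\end{proof}

In the following applications, a rectangular grid is padded to a square by a single path of weight $-\infty$ from its last vertex, with all other new edges absent.

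\paragraph{Discrete Fr\'echet Distance:}
For points $x_0,\dots,x_n$ and $y_0,\dots,y_n$, give each edge that enters $(i,j)$ the weight $\mathrm{dist}(x_i,y_j)$. Paths correspond to couplings of the two sequences. The discrete Fr\'echet distance is the larger of $\mathrm{dist}(x_0,y_0)$ and the bottleneck value. We use no property of the distance other than efficient evaluation and comparison.

\paragraph{Bottleneck Edit Distance:}
For strings $X$ and $Y$, weight the three edges that enter $(i,j)$ by the costs of deleting $X[i]$, inserting $Y[j]$, and aligning $X[i]$ with $Y[j]$. Theorem~\ref{thm:bottleneck} then minimizes the cost of the most expensive operation. For arbitrary nonnegative costs, this also decides whether the weighted edit distance is zero.

\paragraph{Interleaving:}
For strings $X,Y,T$ with $|T|=|X|+|Y|$, keep the edge from $(i-1,j)$ to $(i,j)$ if $X[i]=T[i+j]$, and the edge from $(i,j-1)$ to $(i,j)$ if $Y[j]=T[i+j]$. Remove all other edges. The paths to $(|X|,|Y|)$ are exactly the ways of writing $T$ as an interleaving of $X$ and $Y$, so Theorem~\ref{thm:grid} applies.

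\begin{thebibliography}{AALM90}

\bibitem[AALM90]{AALM90}
A.~Apostolico, M.~J. Atallah, L.~L. Larmore, and S.~McFaddin.
Efficient parallel algorithms for string editing and related problems.
\emph{SIAM Journal on Computing}, 19(5):968--988, 1990.

\bibitem[ABI$^+$20]{ABI20}
A.~Ambainis, K.~Balodis, J.~Iraids, K.~Khadiev, V.~K\c{l}evickis, K.~Pr\={u}sis, Y.~Shen, J.~Smotrovs, and J.~Vihrovs.
Quantum lower and upper bounds for 2D-grid and Dyck language.
In \emph{MFCS}, 2020. arXiv:2007.03402.

\bibitem[ACR$^+$10]{ACR10}
A.~Ambainis, A.~M. Childs, B.~W. Reichardt, R.~\v{S}palek, and S.~Zhang.
Any AND-OR formula of size $N$ can be evaluated in time $N^{1/2+o(1)}$ on a quantum computer.
\emph{SIAM Journal on Computing}, 39(6):2513--2530, 2010.

\bibitem[AG95]{AG95}
H.~Alt and M.~Godau.
Computing the Fr\'echet distance between two polygonal curves.
\emph{International Journal of Computational Geometry and Applications}, 5:75--91, 1995.

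\bibitem[BBHT98]{BBHT98}
M.~Boyer, G.~Brassard, P.~H{\o}yer, and A.~Tapp.
Tight bounds on quantum searching.
\emph{Fortschritte der Physik}, 46:493--505, 1998.

\bibitem[BEG$^+$21]{BEG21}
M.~Boroujeni, S.~Ehsani, M.~Ghodsi, M.~HajiAghayi, and S.~Seddighin.
Approximating edit distance in truly subquadratic time: Quantum and MapReduce.
\emph{Journal of the ACM}, 68(3), 2021.

\bibitem[BJY24]{BJY24}
A.~Belovs, S.~Jeffery, and D.~Yolcu.
Taming quantum time complexity.
\emph{Quantum}, 8, 2024. arXiv:2311.15873.

\bibitem[BPS21]{BPS21}
H.~Buhrman, S.~Patro, and F.~Speelman.
A framework of quantum strong exponential-time hypotheses.
In \emph{STACS}, 2021.

\bibitem[Bri14]{Bri14}
K.~Bringmann.
Why walking the dog takes time: Fr\'echet distance has no strongly subquadratic algorithms unless SETH fails.
In \emph{FOCS}, 2014. arXiv:1404.1448.

\bibitem[CH26]{CH26}
T.~M. Chan and I.~M. Hair.
Shaving two logs for discrete and continuous Fr\'echet distance, 2026. arXiv:2610.16360.

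\bibitem[CKK$^+$22]{CKK22}
A.~M. Childs, R.~Kothari, M.~Kovacs-Deak, A.~Sundaram, and D.~Wang.
Quantum divide and conquer, 2022. arXiv:2210.06419.

\bibitem[Cor25]{Cor25}
A.~Cornelissen.
Quantum algorithms through graph composition. Preprint, 2025.

\bibitem[EM94]{EM94}
T.~Eiter and H.~Mannila.
Computing discrete Fr\'echet distance.
Technical Report CD-TR 94/64, TU Vienna, 1994.

\bibitem[GJKT24]{GJKT24}
D.~Gibney, C.~Jin, T.~Kociumaka, and S.~V. Thankachan.
Near-optimal quantum algorithms for bounded edit distance and Lempel--Ziv factorization.
In \emph{SODA}, pages 3302--3332, 2024.

\bibitem[Gro96]{Gro96}
L.~K. Grover.
A fast quantum mechanical algorithm for database search.
In \emph{STOC}, pages 212--219, 1996.

\bibitem[Hir75]{Hir75}
D.~S. Hirschberg.
A linear space algorithm for computing maximal common subsequences.
\emph{Communications of the ACM}, 18(6):341--343, 1975.

\bibitem[LS26]{LS26}
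T.~Lee and M.~Santha.
The quantum query complexity of the semigroup product problem, 2026. arXiv:2609.39974.

\bibitem[MR26]{MR26}
X.~Mao and A.~Rubinstein.
Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time, 2026. arXiv:2603.29702.

\bibitem[Ope26]{Ope26}
OpenAI.
An almost-linear approximation scheme for edit distance.
Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem[WF74]{WF74}
R.~A. Wagner and M.~J. Fischer.
The string-to-string correction problem.
\emph{Journal of the ACM}, 21(1):168--173, 1974.

\end{thebibliography}
\end{document}
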